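\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ka}{\mathsf a}
\newcommand{\ks}{\mathsf s}
\newcommand{\kd}{\mathsf d}
\newcommand{\kc}{\mathsf c}
\newcommand{\kz}{\mathsf z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sO}{\mathsf O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\lk}{\lessapprox}

\title{Finite-Time Blowup for Unforced 3D Navier--Stokes with Generalised Diffusion up to the Lions Exponent}
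\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Lions and Tao, the three-dimensional Navier--Stokes equations with diffusion $m(D)$ are globally regular for every symbol with $m(\zeta)\ge|\zeta|^{5/2}(\log(e+|\zeta|))^{-1/2}$. We show that this criterion is sharp up to the power of the logarithm. For an absolute constant $q$, we construct a symbol $m(\zeta)\ge|\zeta|^{5/2}(\log(e+|\zeta|))^{-q}$ and a Schwartz datum whose solution blows up in finite time. The nonlinearity is the true one and there is no force. Almost all of the kinetic energy disappears at the singular time, so every Leray--Hopf solution with this datum violates the energy equality. For each $1\le\alpha<\frac54$ we also obtain blowup for an elliptic symbol of order $2\alpha$, comparable to $|\zeta|^{2\alpha}$ from above and below. The symbols are not radial.
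\end{abstract}

\section{Introduction}

This paper concerns the regularity problem for the unforced Navier--Stokes equations with generalised diffusion,
\begin{equation}\label{eq:main}
\partial_tu+u\cdot\nabla u+\nabla p+m(D)u=0,\qquad\nabla\cdot u=0,\qquad x\in\RR^3 .
\end{equation}
The operator $m(D)$ is the Fourier multiplier with an even symbol $m\ge0$. The choice $m=|\zeta|^2$ gives the classical equations, and $m=|\zeta|^{2\alpha}$ the fractional ones.

Lions~\cite{lions} proved global regularity for $\alpha\ge\frac54$. Tao~\cite{tao-log} extended this to every symbol satisfying $m(\zeta)\ge|\zeta|^{5/2}\ell(|\zeta|)$ for large $\zeta$, where $\ell$ is nonincreasing and $\int_1^\infty\ell^2\,\frac{dr}r=\infty$. On the torus, Barbato, Morandin, and Romito~\cite{bmr} weakened the last condition to $\int_1^\infty\ell\,\frac{dr}r=\infty$, under a mild monotonicity assumption. For $\ell=(\log r)^{-q}$ these conditions read $q\le\frac12$ and $q\le1$. Both theorems ask only for a lower bound on the symbol. It is natural to ask how far this bound can be lowered before singularities appear.

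The exponent $\frac54$ is known to be sharp for \emph{uniqueness}. Below it, Luo and Titi~\cite{luo-titi} constructed nonunique distributional solutions, and Romito and Triggiano~\cite{rt} reached the logarithmic range $q>1$. For Leray--Hopf solutions with a singular force, the construction of Albritton, Bru\'e, and Colombo~\cite{abc} was extended up to $\alpha=\frac54$ by Khor, Miao, and Su~\cite{kms}. Khor and Su~\cite{khor-su} then identified $q=\frac12$ as the threshold for forces in the energy-dual space. Their paper is our starting point. None of these results shows that a smooth solution can break down.

Blowup, on the other hand, is known only for weaker diffusion or for a different nonlinearity. C\'ordoba, Mart\'inez-Zoroa, and Zheng~\cite{cmz} obtained it for small $\alpha$ with a force. For $\alpha=1$, OpenAI~\cite{openai} proved blowup with a smooth force (see also Lei and Ren~\cite{lei-ren}), and Alp\"oge and Buckmaster~\cite{ab} have announced a computer-assisted proof without force. Tao's construction~\cite{tao-avg} works up to the Lions exponent, but it replaces $u\cdot\nabla u$ by an averaged operator. Other models were studied by Miller~\cite{miller} and Palasek~\cite{palasek}. To our knowledge, no blowup for~\eqref{eq:main} was known for any symbol $m\gtrsim|\zeta|^{2\alpha}$ with $\alpha>1$, even with a smooth force.

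We prove blowup for~\eqref{eq:main} in the whole range $1\le\alpha<\frac54$, and also at the Lions exponent with a logarithmic loss.

\subsection{Notation and Main results}

All our symbols have polynomial growth. The energy method for the Euler equations~\cite[Chapter~3]{mb} applies to~\eqref{eq:main}, since $m(D)$ is nonnegative and commutes with derivatives. Thus a divergence-free Schwartz datum has a unique maximal \emph{smooth solution} $u\in\bigcap_sC^1([0,T_*);H^s)$. It depends continuously on the datum, and it continues as long as its $H^3$ norm is bounded.

\begin{theorem}\label{thm:log}
There is an absolute constant $q<\infty$ with the following property. For every $\varepsilon\in(0,1)$ there are an even symbol $m\in C^\infty(\RR^3\setminus\{0\})$ with
\begin{equation}\label{eq:log}
\frac{|\zeta|^{5/2}}{(\log(e+|\zeta|))^{q}}\le m(\zeta)\le C|\zeta|^{5/2}\exp\big(C(\log(e+|\zeta|))^{3/4}\big)
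\end{equation}
and a real divergence-free Schwartz datum $u_0$ for which $T_*<\infty$. Along a sequence $t_n\uparrow T_*$,
\begin{equation}\label{eq:escape}
\|u(t_n)\|_{L^\infty}\to\infty,\qquad\|\mathbf 1_{|D|\ge3^n}u(t_n)\|_{L^2}^2\ge(1-\varepsilon)\|u_0\|_{L^2}^2 .
\end{equation}
\end{theorem}

Below the Lions exponent, the diffusion can be chosen to have the same strength as $(-\Delta)^\alpha$.

\begin{theorem}\label{thm:power}
Let $1\le\alpha<\frac54$. There are an even symbol $m\in C^\infty(\RR^3\setminus\{0\})$ with
\[
|\zeta|^{2\alpha}\le m(\zeta)\le C|\zeta|^{2\alpha},\qquad m(9\zeta)=9^{2\alpha}m(\zeta),
\]
and a real divergence-free Schwartz datum for which $T_*<\infty$ and $\limsup_{t\uparrow T_*}\|u(t)\|_{L^\infty}=\infty$.
\end{theorem}

The scaling law implies $|\partial^\beta m|\lesssim_\beta|\zeta|^{2\alpha-|\beta|}$, so this $m$ is an elliptic symbol of order $2\alpha$.

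As in~\cite{khor-su}, a Leray--Hopf solution is a distributional solution which is weakly continuous in $L^2$ and satisfies the energy inequality from time zero and from almost every later time.

\begin{corollary}\label{cor:energy}
With $m$ and $u_0$ as in Theorem~\ref{thm:log}, every Leray--Hopf solution satisfies
\begin{equation}\label{eq:defect}
\frac12\|u(t)\|_{L^2}^2+\int_0^t\|m(D)^{1/2}u\|_{L^2}^2\,dt'\le\frac\varepsilon2\|u_0\|_{L^2}^2
\end{equation}
at $t=T_*$. There is a Leray--Hopf solution which satisfies~\eqref{eq:defect} for all $t\ge T_*$.
\end{corollary}

\begin{remark}
Our symbols belong to the class considered in~\cite{tao-log}, but they are neither radial nor smoothly varying. We do not prove blowup for $(-\Delta)^\alpha$ itself. Theorem~\ref{thm:power} does show that a proof of regularity for some $\alpha<\frac54$ must use more about the diffusion than ellipticity and symbol estimates, however much it uses about the nonlinearity. The constant $q$ is large, and we do not know whether every $q>1$ is possible.
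\end{remark}

\subsection{Proof method and organisation}

The symbol is large except on thirty small balls at each frequency scale $3^j$. Up to small errors, \eqref{eq:main} then reduces to a system for wave packets, and the arithmetic of the centres leaves only six interactions. Nearly all the energy lies in one family of \emph{main} packets, with amplitude $a$. These amplify a weak \emph{signal} $\sigma$. The signal and the main packets together drive a \emph{catalyst}, which turns the main packets into those of the next scale, with amplitude $b$. The leading dynamics is
\[
a'=-ab\sigma,\qquad b'=a^2\sigma,\qquad\sigma'=a^2\sigma .
\]
The signal starts from an exponentially small seed, planted by the previous transfer. This has two effects. First, each transfer is complete before the next begins. Second, the signal grows fastest at the centre of the packet, so it is almost a point mass by the time it acts. The transfer therefore has rank one, and it concentrates the energy in all three space directions with almost no loss. This is what allows us to reach the exponent $\frac54$.

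The idea of a delayed and abrupt transfer, built from an amplifier and a rotor, is due to Tao~\cite{tao-avg}. The task here is to realise it with the true nonlinearity. Restricting that nonlinearity to a symmetric set of modes was used by Miller~\cite{miller}, and frequency sets with prescribed resonances go back to~\cite{ckstt}. Our amplifier is the classical triad instability~\cite{waleffe} with one damped wave, and the catalyst is produced by the lift-up effect~\cite{ep}. The sharpening of the signal is known in optics as gain narrowing.

Section~\ref{sec:symbol} defines the symbol, and Section~\ref{sec:env} derives the equations for the packets. Section~\ref{sec:step} analyses one transfer. The iteration has at most two expanding directions, which we control in Section~\ref{sec:blowup} by Brouwer's theorem.

\section{The carrier frequencies and the symbol}\label{sec:symbol}

Let $f_i=2e_i-\frac12(e_1+e_2+e_3)$, and let $g_1,g_2,g_3$ be the dual basis. A triple $k=(k_1,k_2,k_3)$ will always denote $\sum k_if_i$, so that
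\[
k\cdot g_i=k_i,\qquad k\cdot k'=4\sum k_ik_i'-\tfrac54\Big(\sum k_i\Big)\Big(\sum k_i'\Big).
\]
The maps $R(k_1,k_2,k_3)=(k_3,k_1,k_2)$ and $\sO(k_1,k_2,k_3)=-(k_2,k_1,k_3)$ are orthogonal, and $\sO$ normalises the group $\mathcal G=\{\pm I,\pm R,\pm R^2\}$. Put $\sT=3\sO$ and
\[
\ka=(-3,1,0),\quad\ks=(0,5,1),\quad\kd=(3,4,1),\quad\kc=(0,8,0),\quad\kz=(3,7,0).
\]
We call these the main, signal, idler, catalyst, and relay frequencies. Their images under $\sT^j\mathcal G$ are the \emph{carriers of level} $j\in\mathbb Z$. We record that
\begin{equation}\label{eq:gram}
|\ka|^2=35,\quad|\ks|^2=59,\quad|\kd|^2=24,\quad|\kc|^2=176,\quad\ka\cdot\kd=0,\quad\kc\cdot\ka=52,\quad\kc\cdot\kd=48 .
\end{equation}

\begin{lemma}\label{lem:res}
Up to $\mathcal G$ and powers of $\sT$, the only triples of carriers with sum zero are given by
\begin{equation}\label{eq:triads}
\ks=\ka+\kd,\quad\ks=R\ka+\kc,\quad\kc=\ka+\kz,\quad\kd=R\ka+\kz,\quad\sT\ka=\ka+\kc,\quad-\sT R^2\ks=\kc+\kz .
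\end{equation}
\end{lemma}

\begin{proof}
Carriers of level $j$ have coordinates in $3^j\mathbb Z^3\setminus3^{j+1}\mathbb Z^3$. Hence the two lowest levels in such a triple agree, and we may take them to be $0$.

Suppose the third level is also $0$. The coordinate sums of $-\ka,\ks,\kd,\kc,\kz$ are $2,6,8,8,10$, so the relation has the type $2+6=8$ or $2+8=10$. The vectors $\ks-R^i\ka$ are $\kd,\kc,(-1,5,4)$, and the vectors $\kz+R^i\ka$ are $\kc,\kd,(4,7,-3)$. This gives the first four relations.

Otherwise the two carriers of level $0$ are opposite modulo $3$. The residue of $\ka$, $\kz$, and $-\kc$ is $(0,1,0)$, while $\ks\equiv(0,-1,1)$ and $\kd\equiv(0,1,1)$. These three residues have disjoint $\mathcal G$-orbits of size six. The only nonzero sums to consider are therefore $\ka+\kc$, $\kc+\kz$, and $\kz-\ka=(6,6,0)$. The last is not a carrier.
\end{proof}

Let $\Pi_k$ be the orthogonal projection onto $k^\perp$. Two waves interact through the bilinear form
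\[
[V_1,V_2]_k=\Pi_k\big((k\cdot V_1)V_2+(k\cdot V_2)V_1\big).
\]
If $k=k^{(1)}+k^{(2)}$ and $V_i\perp k^{(i)}$, expanding the projection gives
\begin{equation}\label{eq:planar}
k^{(2)}\cdot[V_1,V_2]_k=\frac{|k^{(1)}|^2-|k^{(2)}|^2}{|k|^2}\,(k^{(2)}\cdot V_1)(k^{(1)}\cdot V_2).
\end{equation}
The main wave will be polarised along $g_3$. The next lemma describes its action on the signal.

\begin{lemma}\label{lem:amp}
For $V\perp\ks$ let $\cD V=[g_3,V]_\kd$ and $\cM V=-[g_3,\cD V]_\ks$. Put $h=\frac\ka{35}-\frac\kd{24}$, $h_+=-\frac{35}{54}h$, and $h_-=g_1+3h$. Then $h_\pm$ form a basis of $\ks^\perp$, and
\[
\cM h_+=\tfrac{11}{59}h_+,\qquad\cM h_-=-h_-,\qquad\kc\cdot h_+=\tfrac13,\qquad\kc\cdot h_-=-\tfrac{54}{35}.
\]
If $V=Jh_++Sh_-$ with $J,S\in\mathbb C$, then $\kc\cdot[V,\cD\bar V]_\ka=2\operatorname{Re}(J\bar S)$.
\end{lemma}

\begin{proof}
Write $\lambda=\ka\cdot V$. By~\eqref{eq:gram}, $\ka\cdot h=1$, $\ks\cdot h=0$, $\kc\cdot h=-\frac{18}{35}$, and $\ka\cdot h_-=0$. Moreover,
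\[
\cD V=V-\lambda g_3+\tfrac\lambda{12}\kd,\qquad\ka\cdot\cD V=\ks\cdot\cD V=\lambda,\qquad\cM V=-V-\tfrac\lambda{12}\Pi_\ks\kd=-V+\tfrac{70}{59}\lambda h .
\]
This gives the eigenvalues. Since $V=\lambda h+Sh_-$ and $\Pi_\ka h=-\kd/24$, we find $[V,\cD\bar V]_\ka=(\lambda\bar S+\bar\lambda S)h_--|\lambda|^2g_3$. The last claim follows from $\lambda=-\frac{35}{54}J$.
\end{proof}

We prove both theorems together. Let $\theta=\frac52-2\alpha\in(0,\frac12]$ for Theorem~\ref{thm:power}, and $\theta=0$ for Theorem~\ref{thm:log}. Let $N$ be a large absolute constant, and let $K_0$ be large depending on everything else. Set
\[
\begin{aligned}
K_j&=K_0,&\nu_j&=(1-9^{-\theta})/(2K_j)&&\text{if }\theta>0,\\
K_j&=(K_0^{4/3}+\max(j,0))^{3/4},\qquad&\nu_j&=K_j^{-3}&&\text{if }\theta=0.
\end{aligned}
\]
We omit the level index when it is clear. The remaining parameters are
\[
\gamma=K^{-N},\quad L=K^2,\quad\kappa=K^{-1/10},\quad E_j=3^{-\theta j},\quad\beta_j=\gamma_j^83^j,\quad\omega_j=\gamma_j3^jE_j\beta_j^{3/2}.
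\]
Here $E_j$, $\beta_j$, and $\omega_j^{-1}$ are the units of $L^2$ norm, bandwidth, and time at level $j$.

Constants in $O(\cdot)$ and $\asymp$ do not depend on $K_0$ or on the level, and $o(1)$ refers to $K_0\to\infty$, uniformly in the level. We write $F\lk G$ or $F=O^*(G)$ if the norm of $F$ is at most $K^CG$ with an \emph{absolute} exponent $C$, independent of $N$. Thus any fixed power of $\gamma$ absorbs these factors. Note that $K_{j+1}-K_j=o(1)$, that $\Lambda_j\coloneqq\beta_{j+1}/\beta_j=3+o(1)$, and that $8\le\omega_{j+1}/\omega_j\le16$.

Let $\rho_0<1$ be the radius of a ball of volume one. Around each carrier of level $j$ and type $k$ place a ball of radius $\rho_k\beta_j$. On this ball put $m=\mu_k\omega_j$, where
\begin{center}
\begin{tabular}{cccccc}
\toprule
$k$&$\ka$&$\ks$&$\kd$&$\kc$&$\kz$\\
\midrule
$\rho_k$&$\rho_0$&$L$&$2L$&$2L$&$\rho_0$\\
$\mu_k$&$\nu$&$\kappa$&$\frac{11}{59}\gamma^{-2}$&$\gamma^{-1}$&$\gamma^{-1}e^K$\\
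\bottomrule
\end{tabular}
\end{center}
Let $\Omega_j=\{3^j\le|\zeta|<3^{j+1}\}$, and let $F_j$ be the part of $\Omega_j$ outside all the balls. Choose a smooth radial function $K(\zeta)=K_j+O(1)$ on $\Omega_j$, constant if $\theta>0$. Outside thin collars around the balls put $m=e^{4K(\zeta)}|\zeta|^{5/2-\theta}$. On the collars take smooth convex combinations of the two definitions. We choose the collars so thin that
\begin{equation}\label{eq:collar}
\int_0^\infty\|e^{-tm}\|_{L^6(F_j)}\,dt\le Ce^{-4K_j}3^{-2j}E_j^{-1}.
\end{equation}
This can be done so that $m$ is $\mathcal G$-invariant and, if $\theta>0$, so that $m(\sT\zeta)=3^{2\alpha}m(\zeta)$.

On $\Omega_j$ we have $m\gtrsim\nu_j\omega_j\gtrsim K_j^{-13N-3}3^{(5/2-\theta)j}$. If $u$ solves~\eqref{eq:main}, then $\lambda u(x,\lambda t)$ solves it with the symbol $\lambda m$. After this normalisation, $m$ has the properties stated in the theorems, with $q=\frac34(13N+3)$.

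\section{The equations in envelope variables}\label{sec:env}

We consider real solutions with $u(gx)=gu(x)$ for $g\in\mathcal G$, a symmetry which the flow preserves. Write $u=i\int e^{ix\cdot\zeta}v(\zeta)\,d\zeta$. Then $v$ is real, $v(g\zeta)=gv(\zeta)$, and
\begin{equation}\label{eq:fourier}
\partial_tv+mv=Q\coloneqq\Pi_\zeta\int(\zeta\cdot v(\eta))\,v(\zeta-\eta)\,d\eta .
\end{equation}
The datum will be supported in the balls of level $0$. For a carrier $k$ of level $0$, the corresponding \emph{envelope} of level $j$ is
\[
V_k(y)=E_j^{-1}\beta_j^{3/2}\int_{|\xi|\le\rho_k}e^{iy\cdot\xi}\,\Pi_k\sO^jv\big(\sO^j(3^jk+\beta_j\xi)\big)\,d\xi .
\]
Let $dy$ be Lebesgue measure divided by $(2\pi)^3$, and let $\|\cdot\|$ be the norm of $L^2(dy)$. Since $v(\zeta)\perp\zeta$, the envelope determines $v$ on its ball, where the $L^2$ norm of $v$ is $(1+o(1))E_j\|V_k\|$. The symmetries give
\[
V_k(-y)=\overline{V_k(y)},\qquad V_{-k}=-\overline{V_k},\qquad V_{Rk}(y)=RV_k(R^{-1}y).
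\]
Bernstein's inequality gives $\|FG\|\lk\|F\|\|G\|$ for envelopes. A prime denotes $\omega_j^{-1}\partial_t$.

Let $U$ be the envelope at $\sT\ka$, that is, the main envelope of level $j+1$ written in the units of level $j$. We introduce scalar components by
\begin{gather*}
A=\frac{g_3\cdot V_\ka}{|g_3|^2},\quad X=\kc\cdot V_\ka,\qquad B=\frac{g_3\cdot U}{|g_3|^2},\quad X^+=\kc\cdot U,\\
V_\ks=\gamma Jh_++\gamma^{-1}Sh_-,\qquad V_\kc=-\tfrac\gamma3W_0g_1+Y_0g_3 .
\end{gather*}
Thus $V_\ka=Ag_3+O(|X|)$ and $U=Bg_3+O(|X^+|)$, so $X$ and $X^+$ are errors of polarisation. Because $\sO g_3=-g_3$ and $\sO\kc=\frac83\sT\ka-3\kc$,
\begin{equation}\label{eq:shift}
(A_{j+1},X_{j+1})(y)=-3^\theta\Lambda^{-3/2}\,(B,3X^+)(\sO y/\Lambda).
\end{equation}
The size of the signal is measured by
\[
\Theta_j=\|J_j\|+\gamma_j^{-2}\|S_j\|,\qquad H_j(t)=e^{-K_j}+\mathbf 1_{j<0}+\sup_{[0,t]}\Theta_j .
\]

We will construct times $0=t_0<t_1<\cdots$ with $t_{n+1}-t_n\le11K_n/\omega_n$, and we call $[t_n,t_{n+1}]$ \emph{step} $n$. In this section we assume that the following bounds hold for all $j$ up to the time considered, with $n$ the index of the current step.
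\begin{itemize}
\item[(H1)] $\|v\|_{L^2(F_j)}\le E_j$, and all envelopes have norm at most $10$.
\item[(H2)] $\|A_j\|\le3$, $\|X_j\|\le K_j\gamma_j^3$, and $H_j\le K_j^3$. For $j<n$, also $H_j\ge K_j^{-1}$.
\item[(H3)] For $j>n$, the envelopes of level $j$ have norm at most $e^{-4K_j/5}$, apart from the main envelopes of level $n+1$.
\end{itemize}

\begin{lemma}\label{lem:env}
We have $\|v\|_{L^2(F_j)}\le e^{-3K_j}E_j$. Each envelope of level $j$ satisfies
\begin{equation}\label{eq:env}
V_k'+\mu_kV_k=\gamma^{-1}\sum P_k[V_{l},V_{l'}]_k+O^*\Big(\gamma^7\|V_k\|+\gamma^7\sum\|V_l\|\|V_{l'}\|+e^{-3K/2}\Big)+\mathcal F_k .
\end{equation}
The sums run over the unordered pairs of carriers with $l+l'=k$, written in the units of level $j$, and $P_k$ projects onto $|\xi|\le\rho_k$. The last term vanishes for $j\ge n-2$, and $\int\|\mathcal F_k\|\,\omega_j\,dt\lk\gamma^7$.
\end{lemma}

\begin{proof}
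We have $\|v\|_{L^2(|\zeta|\ge3^j)}\le CE_j$, by (H1) if $\theta>0$ and by the energy identity if $\theta=0$. Split the convolution in~\eqref{eq:fourier} according to whether one of the frequencies is below $3^{j-1}$. Young's inequality gives
\[
\|Q\|_{L^3(\Omega_j)}\le C3^j\Big(E_j\sum_{i\le j}\|v\|_{L^{6/5}(\Omega_i)}+3^jE_j^2\Big)\le C3^{2j}E_j^2 .
\]
The first claim follows from Duhamel's formula and~\eqref{eq:collar}. The same splitting now shows that interactions involving a frequency outside the balls contribute at most $e^{-2K}$ to~\eqref{eq:env}.

Consider three balls containing frequencies with sum zero, and let $i$ be their highest level. The sum of their centres is $O(L_i\beta_i)$. If the lowest level $i'$ has $3^{i'}\ge CL_i\beta_i$, this sum is zero, since it has coordinates in $3^{i'}\mathbb Z^3$. Otherwise the other two centres have sum $O(L_i\beta_i)$. They then have comparable levels, and so are opposite. This leaves three kinds of interaction.

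For the exact relations we replace $\zeta$ by the centre of its ball and insert the projections $\Pi_l$, $\Pi_{l'}$. The relative error is $O^*(\gamma^8)$, and the scaling factor is $3^jE_j\beta_j^{3/2}/\omega_j=\gamma^{-1}$.

Next, a ball interacts with itself through the balls at frequencies $O(L_j\beta_j)$. On those, $v$ has $L^1$ norm at most
\[
C\sum_{3^i\le CL_j\beta_j}(L_i\beta_i)^{3/2}E_i\lk\gamma^{8(3/2-\theta)}\beta_j^{3/2}E_j .
\]
Since $\theta\le\frac12$, this gives the error $\gamma^7\|V_k\|$.

Finally, two opposite balls of level $i$ act on level $j$ if $3^{j-i}\le CL_i\gamma_i^8$. By (H3), the levels $i\ge n+2$ contribute at most $e^{-3K/2}$. The others define $\mathcal F_k=O^*(\gamma^{-1})$. This term is present only in the steps with $3^{j-n}\le CL_j\gamma_j^8$, whose total duration is $O^*(\gamma^8)/\omega_j$.
\end{proof}

From now on we subtract from $V_k$ the Duhamel integral of $\mathcal F_k$, without changing notation. This alters only the levels $j\le n-3$, and only by $O^*(\gamma^7)$. It replaces $\mathcal F_k$ by an error $O^*(\gamma^6)$ at the levels $j\le n-2$, where $H_j\ge K_j^{-1}$. So the last two errors in~\eqref{eq:env} are always $O^*(\gamma^6H_j)$.

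The idler, catalyst, and relay are strongly damped, and we now eliminate them. Put $c_0=\frac{59}{11}$ and
\[
\tilde A=A\circ R^{-1},\qquad I=\frac3\gamma\,\kc\cdot V_\ks=J-\tfrac{162}{35}\gamma^{-2}S,\qquad W=\overline{\tilde A}\,I,\qquad Y=-\bar XB-\bar AX^+ .
\]
Let $P$, $P^+$, and $P_L$ project onto the balls of radii $\rho_0$, $\Lambda\rho_0$, and $L$. Let $\nu^+=\nu_{j+1}\omega_{j+1}/\omega_j$.

\begin{proposition}\label{prop:reduced}
Suppose that at every level the relations
\begin{equation}\label{eq:slave}
\begin{aligned}
W_0&=W+O^*(\gamma H),&V_\kd&=-c_0\gamma\bar A\,\cD V_\ks+O^*(\gamma^4H),\\
Y_0&=Y+O^*(\gamma^4H),\quad&V_\kz&=\gamma e^{-K}\big(P(\bar AW)g_3+O^*(\gamma H)\big)
\end{aligned}
\end{equation}
hold at $t=0$. Then they persist, and
\begin{equation}\label{eq:sizes}
\|B\|\lk H,\qquad\|X^+\|\lk\gamma^3H,\qquad\|S\|\lk\gamma^3H+e^{-K}.
\end{equation}
With $\epsilon_\pm=\gamma+\Theta_{j\pm1}$, the principal components satisfy
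\begin{equation}\label{eq:ABJ}
\begin{aligned}
A'+\nu A&=-P(\bar WB)+O^*(\epsilon_-),\\
B'+\nu^+B&=P^+(WA)+O^*(\epsilon_+),\\
J'+\kappa J&=P_L(|A|^2J)+\cS_j+O^*(\gamma H),
\end{aligned}
\end{equation}
and the others satisfy
\begin{equation}\label{eq:XXS}
\begin{aligned}
X'+\nu X&=P\big(-\tfrac{139}{35}\bar WX^++2c_0A\operatorname{Re}(J\bar S)+\tfrac{117}{35}(I\bar Y)\circ R\big)+O^*(\gamma^3\epsilon_-),\\
(X^+)'+\nu^+X^+&=-\tfrac{47}{105}P^+(WX)+O^*(\gamma^3\epsilon_+),\\
S'+\kappa S&=-c_0P_L(|A|^2S)+\tilde AY+O^*(\gamma^4).
\end{aligned}
\end{equation}
The seed produced by level $j$ is
\begin{equation}\label{eq:seed}
\cS_{j+1}(y)=b_je^{-K}\big(WP(\bar AW)\big)(\mathcal Oy/\Lambda),
\end{equation}
where $b_j$ is real, $|b_j|\asymp1$, and $\mathcal O$ is orthogonal. Finally,
\begin{equation}\label{eq:Theta}
\Theta'\le(\|A\|^2-\kappa)\Theta+O^*(\gamma H+\|\cS_j\|).
\end{equation}
\end{proposition}

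\begin{proof}
All suprema are taken over the past. If $f'+\mu f=\mu(F+G)$ with $\mu>0$, then
\begin{equation}\label{eq:relax}
\|f\|\le\|f(0)\|+\sup\|F+G\|,\qquad\|f-F\|\le\|(f-F)(0)\|+\mu^{-1}\sup\|F'\|+\sup\|G\| .
\end{equation}
Since $\ka\cdot V_\kc=\gamma W_0$ and $\ks\cdot V_\kc=Y_0$, the definition of the bracket gives
\begin{equation}\label{eq:brackets}
\begin{aligned}
[V_\ka,V_\kc]_{\sT\ka}&=\gamma W_0Ag_3+O^*(\|X\|\|V_\kc\|),&[V_\ks,V_{-R\ka}]_\kc&=-\tfrac\gamma3Wg_1+O^*(\|X\|\|V_\ks\|),\\
[U,V_{-\kc}]_\ka&=-\gamma\bar W_0Bg_3+O^*(\|X^+\|\|V_\kc\|),&[U,V_{-\ka}]_\kc&=Yg_3+O^*(\|X\|\|X^+\|),\\
[V_\kc,V_{-\ka}]_\kz&=\gamma W_0\bar Ag_3+O^*(\|X\|\|V_\kc\|),&[V_{R\ka},V_\kc]_\ks&=\tilde AY_0g_1+O^*(\|X\|\|V_\kc\|).
\end{aligned}
\end{equation}

We begin with the sizes. Let $M=\sup\|V_\kc\|$. By~\eqref{eq:triads}, \eqref{eq:env}, and~\eqref{eq:relax},
\begin{gather*}
\|V_\kz\|\lk e^{-K}(M+\sup\|V_\kd\|+\gamma H),\qquad\|V_\kd\|\lk\gamma^2H+\gamma\sup\|V_\kz\|,\\
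M\lk\gamma H+\sup(\|V_\kz\|+\gamma^3\|B\|+\|X^+\|).
\end{gather*}
We claim that $\|B\|+\gamma^{-3}\|X^+\|\lk H+M/\gamma$. For $j<n$ this follows from (H2). For $j\ge n$, the envelope $U$ starts from zero and is damped at a rate $\nu^+\ge K^{-3}$. By (H3), all the brackets in its equation except $[V_\ka,V_\kc]$ contribute at most $e^{-3K/2}$, and the claim follows from~\eqref{eq:brackets}. Absorbing the small multiples of $M$, we obtain the first two bounds in~\eqref{eq:sizes} and
\[
\|V_\kc\|\lk\gamma H,\qquad\|V_\kd\|\lk\gamma^2H,\qquad\|V_\kz\|\lk\gamma e^{-K}H .
\]

The equations for the damped envelopes now read
\begin{gather*}
\gamma W_0'+W_0=W+O^*(\gamma^3H),\qquad\gamma Y_0'+Y_0=Y+O^*(\gamma^4H),\\
V_\kd'+\mu_\kd V_\kd=-\gamma^{-1}\bar A\,\cD V_\ks+O^*(\gamma^3H),\qquad V_\kz'+\mu_\kz V_\kz=P(\bar AW_0)g_3+O^*(\gamma H).
\end{gather*}
In particular $\|Y_0\|\lk\gamma^3H$. Then~\eqref{eq:env} gives $\|V_\ka'\|\lk1$ and $\|V_\ks'\|\lk\gamma H$, and~\eqref{eq:relax} yields~\eqref{eq:slave} for $W_0$, $V_\kd$, and $V_\kz$.

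The last relation in~\eqref{eq:triads} contributes
\[
\gamma^{-1}[V_\kz,V_\kc]_{\kc+\kz}=-\gamma e^{-K}\big(WP(\bar AW)g_3+O^*(\gamma)\big).
\]
We pass to the units of level $j+1$ and apply $-R$, which takes $-R^2\ks$ to $\ks$ and $g_3$ to $-g_1$. Since $g_1=\frac{162}{35}h_++h_-$, this gives a seed of the form~\eqref{eq:seed}. The signal equation of level $j$ therefore becomes
\[
V_\ks'+\kappa V_\ks=P_L\big(c_0|A|^2\cM V_\ks+\gamma^{-1}\tilde AY_0g_1\big)+\tfrac{35}{162}\gamma\cS_jg_1+O^*(\gamma^3H+\gamma^2e^{-K}).
\]
Here $\|\cS_j\|\lk e^{-K}$, and $\|A\|_{L^\infty}\le\|A\|$ by the choice of $\rho_0$. Lemma~\ref{lem:amp} gives the equation for $J$, the bound for $S$, and~\eqref{eq:Theta}. It also gives the equation for $S$, with $Y_0$ in place of $Y$.

The equations for $A$ and $B$ follow from~\eqref{eq:brackets}. For $X$ and $X^+$ we use~\eqref{eq:planar}, \eqref{eq:gram}, and $R\kc=8R\ka+3\kc$. They give the identities
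\begin{gather*}
\kc\cdot[V_\ka,V_\kc]_{\sT\ka}=-\tfrac{47}{105}\gamma W_0X,\qquad\kc\cdot[U,V_{-\kc}]_\ka=-\tfrac{139}{35}\gamma\bar W_0X^+,\\
R\kc\cdot[V_\ks,V_{-\kc}]_{R\ka}=\tfrac{117}{35}\gamma I\bar Y_0 .
\end{gather*}
By Lemma~\ref{lem:amp}, $\kc\cdot[V_\ks,V_{-\kd}]_\ka=2c_0\gamma A\operatorname{Re}(J\bar S)+O^*(\gamma^5)$. The terms containing $V_\kz$ are exponentially small. Each main envelope also receives the corresponding terms of the adjacent level, and these account for $\Theta_{j\pm1}$ in the errors.

This proves~\eqref{eq:XXS} with $Y_0$ in place of $Y$, and so $\|X'\|\lk\gamma^3$. Separating the cases $j<n$ and $j\ge n$ as before, we also get $\|B'\|+\gamma^{-3}\|(X^+)'\|\lk H$. Hence $\|Y'\|\lk\gamma^3H$, and~\eqref{eq:relax} gives $Y_0=Y+O^*(\gamma^4H)$.
\end{proof}

\section{Transfer of energy between consecutive levels}\label{sec:step}

Let $\phi(y)=\int_{|\xi|\le\rho_0}e^{iy\cdot\xi}\,d\xi$ and $\psi(y)=\Lambda^{3/2}\phi(\Lambda y)$. These functions are real and even, with norm one. They represent evaluation at the origin: $\int A\phi\,dy=A(0)$ and $\int B\psi\,dy=\Lambda^{-3/2}B(0)$. Also $\phi(0)=1$ and $1-\phi^2\asymp\min(|y|^2,1)$.

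The absolute constants $C_*,N_0,N_1,N$ are chosen large in this order.

\begin{definition}\label{def:charged}
Level $n$ is \emph{charged} at time $t_n$ if (H1)--(H3) hold up to $t_n$, and at that time:
\begin{itemize}
\item[(a)] At level $n$, $\|A-A(0)\phi\|\le K^{-3/4}$ and $\|X-X(0)\phi\|\le\gamma^3$.
\item[(b)] At level $n$, there are $s\in\RR$ and a function $J_0$ with
\[
\|J-sJ_0\|\le\gamma^{3/4}|s|,\qquad K^{-N_0}H\le|s|\le e^{-K+K^{1/4}} .
\]
The Fourier transform of $J_0$ is real and supported in $|\xi|\le L/2$. For some function $G$,
\[
|J_0-G|\le C_*|y|,\qquad\max(0,1-C_*K|y|^2)\le G\le1\qquad\text{on }|y|\le K^{-1/4}.
\]
\item[(c)] For $j>n$, $\Theta_j\le\gamma_j^{3/4}e^{-K_j}$ on $[0,t_n]$.
\item[(d)] For $j<n$, $\|A_j\|\le K_j^{-1/2}$, $\|X_j\|\le K_j^{1/2}\gamma_j^3$, $\Theta_j\le\gamma_j^{1/2}$, and $H_j\ge K_j^{-1}$.
\end{itemize}
We then put $r_n=A(0)$ and $\mathbf p_n=\big(20(r_n^2-1),\,X(0)/(\gamma^3r_n)\big)\in\RR^2$.
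\end{definition}

\begin{proposition}\label{prop:step}
Suppose that level $n$ is charged at $t_n$ and $|\mathbf p_n|_\infty\le2$. Then the solution stays smooth up to a time $t_{n+1}\le t_n+11K_n/\omega_n$, at which level $n+1$ is charged. This time depends continuously on $t_n$ and $u(t_n)$. Moreover,
\begin{equation}\label{eq:map}
\mathbf p_{n+1}=\mathbf D\mathbf p_n+o(1),\qquad\mathbf D=\operatorname{diag}\big(9^\theta,-\tfrac{47}{35}\big).
\end{equation}
If $\theta=0$, the first component of the error is $O(K_n^{-3/2})$.
\end{proposition}

\begin{proof}
Unindexed quantities belong to level $n$. Put $\tau=\omega_n(t-t_n)$, $r=r_n$, and
\begin{gather*}
a=A(0),\qquad b=\Lambda^{-3/2}B(0),\qquad\Phi=\int_0^\tau(|A|^2-\kappa)\,d\tau',\\
J^\circ=sJ_0e^\Phi,\qquad\cE=|s|e^{\Phi(0)},\qquad\sigma=\Lambda^{3/2}\int\phi J^\circ\,dy .
\end{gather*}
The argument $0$ refers to $y$. The functions $a,b,\sigma$ are real, and $\Phi$ is even in $y$. Define $\tau_1\le10K$ and $\tau_2$ by
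\begin{equation}\label{eq:tau1}
|J(0)|\big|_{\tau=0}\;\exp\int_0^{\tau_1}(r^2e^{-2\nu\tau}-\kappa)\,d\tau=K^{-N_1},\qquad\tau_2=\tau_1+K^{1/5}.
\end{equation}
By (b), the first factor is $|s|(1+o(1))=e^{-K+O(K^{1/4})}$. We have $|r^2-1|\le\frac1{10}$ and $2\nu K\le\frac23$, so the integrand is positive on $[0,10K]$ and its integral exceeds $\frac54K$. Hence $\tau_1$ is unique, $\tau_1\ge K/2$, and $\tau_1$ depends continuously on $u(t_n)$. We let $t_{n+1}$ correspond to $\tau_2$.

We argue by continuity on $[0,\tau_2]$. Besides (H1)--(H3) we assume $\|A-a\phi\|\le K^{-2/3}$ and
\begin{equation}\label{eq:boot}
\begin{aligned}
&|a-re^{-\nu\tau}|\le K^{-2}&&\text{for }\tau\le\tau_1,\\
&|\sigma|\le3,\qquad\textstyle\int_{\tau_1}^\tau\|A\|^2\le(N_1+3)\log K&&\text{for }\tau\ge\tau_1 .
\end{aligned}
\end{equation}
We will improve all these upper bounds. On a compact interval of smoothness they hold with room to spare when $|j|$ is large, so only finitely many levels are at issue. Lemma~\ref{lem:env} and Proposition~\ref{prop:reduced} already improve (H1).

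\medskip\emph{The inactive levels.} The bounds in (d) persist for $j<n$. Indeed, while they hold, Proposition~\ref{prop:reduced} gives at level $j$
\[
\Theta'\le-\tfrac\kappa2\Theta+O^*(\gamma),\qquad\|A\|'\le-\nu\|A\|+O^*(\gamma^{1/2}),\qquad\|X\|'\le-\nu\|X\|+O^*(\gamma^{7/2}).
\]
Each right side is negative when the corresponding bound is attained. In the same way (c) persists for $j\ge n+2$, because there $\|\cS_j\|\le e^{-2K_j}$ and $\Theta'\le-\frac\kappa2\Theta+O^*(\gamma e^{-K})$. Consequently, at level $n$ we have $\epsilon_\pm\lk\gamma^{1/2}$ and $\|\cS_n\|\lk\gamma H$.

\medskip\emph{Growth of the signal.} The function $\Phi$ has spectrum in $|\xi|\le2$ and is bounded by $CK$. Truncate the exponential series at order $L/20$. This shows that $e^\Phi$ is within $e^{-K^2}$, in $C^2$, of a function with spectrum in $|\xi|\le L/10$. Thus $J^\circ$ solves $J'+\kappa J=P_L(|A|^2J)$ up to a negligible error. We will drop $P_L$ in the same way twice more.

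Since $\|A\|^2=a^2+\|A-a\phi\|^2$, the propagator in~\eqref{eq:Theta} is at most $2\cE(\tau)/\cE(\tau')$. On $[0,\tau_1]$, the function $\cE$ increases to $\cE(\tau_1)\asymp K^{-N_1}$. Gronwall's inequality and (b) give
\[
H\le4K^{N_0}\cE,\qquad\|J-J^\circ\|\le\gamma^{7/10}\cE\qquad(\tau\le\tau_1).
\]
We choose $N_1$ so large that, by~\eqref{eq:sizes}, \eqref{eq:ABJ}, and~\eqref{eq:XXS}, the quantities
\begin{equation}\label{eq:wait}
H,\quad\|B\|,\quad\|A-e^{-\nu\tau}A|_{\tau=0}\|,\quad\gamma^{-3}\big(\|X^+\|+\|S\|+\|X-e^{-\nu\tau}X|_{\tau=0}\|\big)
\end{equation}
are at most $K^{-50}$ on $[0,\tau_1]$. This improves the assumptions on level $n$ there. By~\eqref{eq:tau1}, the value $a_1=a(\tau_1)$ satisfies
\begin{equation}\label{eq:a1}
a_1^2=r^2+O(K^{-2})\quad\text{if }\theta=0,\qquad a_1^2=r^2-1+9^{-\theta}+o(1)\quad\text{if }\theta>0 .
\end{equation}
In particular $a_1^2\ge\frac15$. On $[\tau_1,\tau_2]$ the propagator is at most $K^{N_1+3}$ by~\eqref{eq:boot}. Using also the bound for $S$ in~\eqref{eq:sizes}, we get
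\begin{equation}\label{eq:JJ}
\|J-J^\circ\|+\|I-J^\circ\|\le\gamma^{2/3}\qquad(\tau_1\le\tau\le\tau_2).
\end{equation}

\medskip\emph{Concentration of the signal.} Let $\tau\ge\tau_1$. The even function $|A|^2$ is within $O(K^{-2/3})$ of $a^2\phi^2$ in $C^2$, and $\int_0^\tau a^2\asymp K$. Therefore
\begin{equation}\label{eq:Phi}
\Phi(0)-\Phi(y)\asymp K\min(|y|^2,1).
\end{equation}
As $\|J_0\|\le2K^{N_0}$, the part of $J^\circ$ in $|y|\ge K^{-1/4}$ has norm at most $\cE e^{-K^{1/3}}$. Together with (b), this gives $\|J^\circ\|\le C\cE$ and $|\sigma|\asymp K^{-3/2}\cE$.

The real part of $J_0$ is even, and its imaginary part is $O(|y|)$. So the first and second moments of $J^\circ$ on $|y|\le K^{-1/4}$ are $O(K^{-5/2}\cE)$. Testing against unit vectors in the ranges of $P$ and $P^+$ and using Taylor's formula, we obtain for $\|F\|_{C^2}\le1$
\begin{equation}\label{eq:point}
P(FJ^\circ)=\Lambda^{-3/2}\sigma F(0)\phi+O(|\sigma|/K),\qquad P^+(FJ^\circ)=\sigma F(0)\psi+O(|\sigma|/K).
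\end{equation}
The same holds for $\overline{J^\circ}$.

\medskip\emph{The transfer.} Changing the signs of $J,S,B,X^+$ if necessary, we assume $\sigma>0$. By~\eqref{eq:ABJ}, \eqref{eq:JJ}, and~\eqref{eq:point},
\begin{equation}\label{eq:ode}
a'=-ab\sigma+O(K^{-1}),\qquad b'=a^2\sigma+O(K^{-1}),\qquad\sigma'=\big(a^2-\kappa+O(K^{-1})\big)\sigma
\end{equation}
on $[\tau_1,\tau_2]$. The derivatives of $A-a\phi$ and $B-b\psi$ are $O(K^{-1})$, so
\begin{equation}\label{eq:shape}
\|A-a\phi\|\le2K^{-3/4},\qquad\|B-b\psi\|\le CK^{-4/5}.
\end{equation}

Up to time $\tau_1+\log^2K$, the system~\eqref{eq:ode} gives $b-\sigma=O(\kappa\log^2K)$ and $a^2+b^2=a_1^2+o(1)$. Hence $\sigma'=(a_1^2-\sigma^2+o(1))\sigma$. So $\sigma$ grows exponentially until it equals $|a_1|/2$, at a time $\tau_*=\tau_1+O(\log K)$. It then stays between $|a_1|/2$ and $|a_1|+o(1)$, and $a$ decays exponentially to $O(K^{-1})$.

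After time $\tau_1+\log^2K$ we still have $b\ge|a_1|/3$ and $\sigma>0$. Hence $a=O(K^{-4/5})$, and $\sigma$ decays at a rate of at least $\kappa/2$. It follows that
\begin{equation}\label{eq:ints}
\int_{\tau_1}^{\tau_2}|a|(\sigma+|b|)+\int_{\tau_1}^{\tau_*}(\sigma+|b|)\le C,\qquad\int_{\tau_1}^{\tau_2}|a||b-\sigma|=o(1),\qquad a\operatorname{sgn}r\ge-CK^{-4/5}.
\end{equation}

Since $\cE(\tau_*)\asymp K^{3/2}$, we have $\int_{\tau_1}^{\tau_2}\|A\|^2=(N_1+\frac32)\log K+O(1)$ and $H\le CK^{3/2}$. This improves~\eqref{eq:boot} and the bounds on $H_n$, $A_n$, and $A_{n+1}$. At $\tau_2$ we have $\|A\|\le3K^{-3/4}$, $\Theta\le\gamma^{1/2}$, and $H\ge K^{-1}$, as required in (d).

The terms containing $W$ cancel in $(\|A\|^2+\|B\|^2)'$, which is thus $O(\nu+\gamma^{1/3})$. So
\[
b(\tau_2)^2=a_1^2+O(K^{-3/2}+\nu K^{1/5}).
\]
By~\eqref{eq:shift}, $r_{n+1}^2=9^\theta b(\tau_2)^2$. With~\eqref{eq:a1}, this proves the first component of~\eqref{eq:map}. The first half of (a) at level $n+1$ follows from~\eqref{eq:shape}.

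\medskip\emph{The polarisation.} Let $S^\circ$ solve $(S^\circ)'=-(c_0|A|^2+\kappa)S^\circ+\tilde AY$ with $S^\circ(\tau_1)=0$. By~\eqref{eq:XXS} and~\eqref{eq:wait}, $\|S-S^\circ\|\le2K^{-50}\gamma^3$. Put $\mathcal X=\gamma^3+\sup_{[\tau_1,\tau]}(\|X\|+\|X^+\|)$. Since $\int_{\tau_1}^{\tau}\|A\|^2=O(\log K)$, the explicit formula for $S^\circ$ gives $\|S^\circ\|_{C^2}\le K^{1/4}\mathcal X$.

We apply~\eqref{eq:point} to~\eqref{eq:XXS}. The values
\[
w_1=X(0),\qquad w_2=\Lambda^{-3/2}X^+(0),\qquad w_3=\Lambda^{-3/2}S^\circ(0)
\]
satisfy, up to errors $O(K^{-3/4}\mathcal X)$,
\begin{equation}\label{eq:w}
\begin{aligned}
w_1'&=-\tfrac{139}{35}a\sigma w_2+2c_0a\sigma w_3-\tfrac{117}{35}\sigma(bw_1+aw_2),\\
w_2'&=-\tfrac{47}{105}a\sigma w_1,\\
w_3'&=-(c_0a^2+\kappa)w_3-a(bw_1+aw_2).
\end{aligned}
\end{equation}
The derivatives of $X-w_1\phi$ and $X^+-w_2\psi$ are also $O(K^{-3/4}\mathcal X)$.

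The propagator of~\eqref{eq:w} is bounded independently of $K$. Indeed, the positive part of $-\sigma b$ has a bounded integral. The term $a^2w_2$ adds at most $\sup|w_2|$ to $w_3$, because of the damping $c_0a^2$. The remaining off-diagonal coefficients have bounded integrals by~\eqref{eq:ints}, and Gronwall's inequality applies. Since the interval has length $K^{1/5}$, we conclude that $\mathcal X\le C\gamma^3$ and $\|X^+-w_2\psi\|\le K^{-1/2}\gamma^3$. This improves the bounds on $X_n$ and $X_{n+1}$, and completes (a) and (d).

To find $w_2(\tau_2)$, substitute the vector
\[
w^*=\big(a,\,-\tfrac{47}{105}b,\,-\tfrac{58}{105(1+c_0)}\sigma\big)
\]
into~\eqref{eq:w}. We have $2c_0/(1+c_0)=\frac{59}{35}$ and
\[
139\cdot47-59\cdot58-117\cdot58=-35\cdot105 .
\]
By~\eqref{eq:ode}, the residual is therefore $O(|a||b-\sigma|+K^{-1})$, and its integral is $o(1)$. Hence $w=w_1(\tau_1)w^*/a_1+o(\gamma^3)$. By~\eqref{eq:wait} and~\eqref{eq:shift}, the ratio $X(0)/A(0)$ is multiplied by $-3\cdot\frac{47}{105}$ from one level to the next, up to $o(\gamma^3)$. This is the second component of~\eqref{eq:map}.

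\medskip\emph{The next seed.} Let $\varrho=\omega_{n+1}/\omega_n$ and
\[
\Gamma(\tau)=\exp\Big(\varrho\int_{\tau_*}^{\max(\tau,\tau_*)}(\|A_{n+1}\|^2-\kappa_{n+1})\Big),\qquad\Psi(y,\tau)=\varrho\int_\tau^{\tau_2}(|A_{n+1}(y)|^2-\kappa_{n+1}).
\]
The function $\Gamma$ is nondecreasing and at most $e^{CK^{1/5}}$, and $\int_0^{\tau_*}\|A_{n+1}\|^2\le C$. Thus~\eqref{eq:Theta} and (c) give
\begin{equation}\label{eq:Hnext}
H_{n+1}\lk e^{-K}\Gamma .
\end{equation}
By Proposition~\ref{prop:reduced} and the persistence of (c), this improves (H3) and the rest of (H2).

Write $\Gamma_2=\Gamma(\tau_2)$. Duhamel's formula gives
\begin{equation}\label{eq:duh}
J_{n+1}(\tau_2)=\varrho\int_0^{\tau_2}\cS_{n+1}e^\Psi\,d\tau+O(\gamma^{3/4}e^{-K}\Gamma_2).
\end{equation}
The seed has spectrum in $|\xi|\le(L+2)/\Lambda$. So the integral changes negligibly when it is truncated to $|\xi|\le L/2$. We write the truncated integral as $s^+J_0^+$ with $J_0^+(0)=1$, and verify (b).

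By~\eqref{eq:wait} and~\eqref{eq:JJ}, we may restrict the integral to $[\tau_1,\tau_2]$ and replace $I$ by $J^\circ$ in~\eqref{eq:seed}. The cost is $O(K^{-10}e^{-K}\Gamma_2)$ in $C^1$. Put $\bar y=\mathcal Oy/\Lambda$. By~\eqref{eq:point} and~\eqref{eq:ints}, the resulting integral is a real constant of size $\asymp e^{-K}$ times
\begin{equation}\label{eq:profile}
J_0(\bar y)\int_{\tau_1}^{\tau_2}\pi(\tau)\big(|a|^3+\eta(\tau)+O(|y|)\big)G_\tau(y)\,d\tau .
\end{equation}
Here $\eta=O(K^{-1})$ is real, and
\[
\pi=\sigma\cE e^{\Psi(0,\tau)},\qquad G_\tau(y)=e^{\Phi(\bar y)-\Phi(0)+\Psi(y,\tau)-\Psi(0,\tau)} .
\]
Since $|\Psi(y,\tau)-\Psi(0,\tau)|\le CK^{1/5}|y|^2$, the estimate~\eqref{eq:Phi} gives $e^{-CK|y|^2}\le G_\tau\le1$ for $|y|\le1$. By~\eqref{eq:ode}, the ratio $\sigma/\cE$ is constant up to a factor $1+o(1)$. Hence
\[
\pi(\tau)\le C\pi(\tau_*)e^{-|\tau-\tau_*|/C},\qquad\int_{\tau_*-1}^{\tau_*}\pi|a|^3\ge\pi(\tau_*)/C .
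\]
The constants in these bounds on $G_\tau$ and $\pi$, and that of the term $O(|y|)$ in~\eqref{eq:profile}, do not depend on $C_*$.

It follows that $|s^+|\asymp e^{-K}\pi(\tau_*)\asymp K^{3/2}e^{-K}\Gamma_2$. With~\eqref{eq:Hnext} and~\eqref{eq:duh}, this proves the first line of (b) and fixes $N_0$.

Let $\bar G$ be the average of $G_\tau$ with the weight $\pi|a|^3$. Both $1-G_\tau$ and $1-\bar G$ are $O(K^{1/2}|y|)$. After we normalise at $y=0$, the terms coming from $\eta$ and from the $C^1$ error are therefore $o(1)|y|$. As $|J_0|\le2$ on $|y|\le K^{-1/4}$, we obtain there
\[
|J_0^+(y)-G(\bar y)\bar G(y)|\le\Big(\frac{C_*}\Lambda+C\Big)|y|,\qquad G(\bar y)\bar G(y)\ge1-\Big(\frac{C_*}{\Lambda^2}+C\Big)K|y|^2,
\]
with $C$ independent of $C_*$. For large $C_*$ this completes (b).

\medskip\emph{Smoothness.} The standard commutator estimate gives
\[
\frac d{dt}\|u\|_{\dot H^3}^2+2\|m(D)^{1/2}u\|_{\dot H^3}^2\le C\sum_j\Big(\sum_{i\le j+2}3^{5i/2}\|v\|_{L^2(\Omega_i)}\Big)3^{6j}\|v\|_{L^2(\Omega_j)}^2 .
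\]
By (H3) and Lemma~\ref{lem:env}, the inner sum is at most $C_n+Ce^{-4K_j/5}3^{(5/2-\theta)j}$, where $C_n$ is independent of $j$ and of time. The second term is $o(1)\inf_{\Omega_j}m$, so the dissipation absorbs it. Hence the $H^3$ norm stays bounded, and the continuity argument reaches $\tau_2$.
\end{proof}

\section{Finite-time blowup}\label{sec:blowup}

\begin{proof}[Proof of Theorems~\ref{thm:log} and~\ref{thm:power}]
Choose $\phi_0$ whose Fourier transform is real, even, smooth, and supported in $|\xi|<\rho_0$, with $\phi_0(0)=1$ and $\|\phi_0-\phi\|\le K_0^{-1}$. Given $\mathbf p=(p_1,p_2)\in[-1,1]^2$, let $r=(1+p_1/20)^{1/2}$. At level $0$ prescribe
\[
A=r\phi_0,\qquad X=\gamma^3rp_2\phi_0,\qquad J=e^{-K_0}\phi_0,\qquad S=0 .
\]
Define $V_\kc$, $V_\kd$, and $V_\kz$ by the leading terms in~\eqref{eq:slave}, with $P$ replaced by a sufficiently close smooth cutoff. Extend by $\mathcal G$, and put $v=0$ outside the balls of level $0$. This gives a real divergence-free Schwartz datum which depends continuously on $\mathbf p$. Level $0$ is charged at $t_0=0$, with $\mathbf p_0=\mathbf p$.

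Proposition~\ref{prop:step} defines $\mathbf p_{n+1}$ as long as $|\mathbf p_0|_\infty,\dots,|\mathbf p_n|_\infty\le2$, and these vectors depend continuously on $\mathbf p$. Let $\chi:\RR^2\to[0,1]$ be continuous, equal to one on $[-1,1]^2$, and supported in $(-2,2)^2$. Put
\[
\mathbf e_n(\mathbf p)=\chi(\mathbf p_0)\cdots\chi(\mathbf p_n)\,(\mathbf p_{n+1}-\mathbf D\mathbf p_n),
\]
with the value zero as soon as one of the factors vanishes. Each $\mathbf e_n$ is continuous on $[-1,1]^2$.

The series $\sum_{i\ge n}\mathbf D^{n-i-1}\mathbf e_i$ converges uniformly in $\mathbf p$, and its sum is $o(1)$ uniformly in $n$. For an eigenvalue of modulus greater than one, this follows from~\eqref{eq:map}. For the eigenvalue $1$, which occurs when $\theta=0$, it follows from
\[
\sum_{i\ge0}K_i^{-3/2}=\sum_{i\ge0}(K_0^{4/3}+i)^{-9/8}=o(1).
\]
By Brouwer's theorem there is $\mathbf p\in[-1,1]^2$ with $\mathbf p=-\sum_{i\ge0}\mathbf D^{-i-1}\mathbf e_i(\mathbf p)$. For this choice, induction on $n$ shows that every cutoff equals one and
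\[
\mathbf p_n=-\sum_{i\ge n}\mathbf D^{n-i-1}\mathbf e_i(\mathbf p)=o(1).
\]
So all the steps take place. The solution is smooth on $[0,\lim t_n)$, and $\lim t_n\le\sum11K_n/\omega_n<\infty$.

Let $\varphi$ be a smooth function equal to one on $|\xi|\le\rho_0$ and supported in $|\xi|\le1$. The multipliers $\varphi((D-\sT^n\ka)/\beta_n)$ are uniformly bounded on $L^\infty$. Apply them to $u(t_n)$ and evaluate at $x=0$. Using Lemma~\ref{lem:env} outside the ball, we find
\[
\|u(t_n)\|_{L^\infty}\gtrsim E_n\beta_n^{3/2}=K_n^{-12N}3^{(3/2-\theta)n}\to\infty .
\]
Hence $T_*=\lim t_n$, which proves Theorem~\ref{thm:power} and the first part of~\eqref{eq:escape}.

If $\theta=0$, the six main balls of level $n$ lie in $|\zeta|\ge3^n$. At time $t_n$ they contribute $6|g_3|^2+o(1)$ to $\|v\|_{L^2}^2$, uniformly in $n$. Also $\|v(0)\|_{L^2}^2=6|g_3|^2+o(1)$. Taking $K_0$ large in terms of $\varepsilon$ gives the second part of~\eqref{eq:escape}.
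\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
The usual relative energy estimate applies because $m\ge0$. It shows that every Leray--Hopf solution agrees with $u$ on $[0,T_*)$. The energy identity and~\eqref{eq:escape} give
\[
\frac12\|\mathbf 1_{|D|<3^n}u(t_n)\|_{L^2}^2+\int_0^{t_n}\|m(D)^{1/2}u\|_{L^2}^2\,dt\le\frac\varepsilon2\|u_0\|_{L^2}^2 .
\]
By the equation and the energy bound, $u(t)$ has a weak limit $u(T_*)$ as $t\uparrow T_*$. Every Leray--Hopf solution takes this value at $T_*$. The fields $\mathbf 1_{|D|<3^n}u(t_n)$ have the same weak limit, and lower semicontinuity gives~\eqref{eq:defect} at $t=T_*$.

Since $m\gtrsim|\zeta|^2$ at high frequencies, Leray's construction provides a Leray--Hopf solution starting from $u(T_*)$. Continuing $u$ by this solution gives~\eqref{eq:defect} at all later times.
\end{proof}

\section{Declaration on the use of generative AI}

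This manuscript was produced by an AI system. The proofs do not rely on machine computation.

\begin{thebibliography}{99}
\bibitem{abc} D. Albritton, E. Bru\'e, and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022).
\bibitem{ab} L. Alp\"oge and T. Buckmaster, announcement of unforced Navier--Stokes blowup (2026), as reported in~\cite{khor-su,lei-ren}.
\bibitem{bmr} D. Barbato, F. Morandin, and M. Romito, \emph{Global regularity for a slightly supercritical hyperdissipative Navier--Stokes system}, Anal. PDE 7 (2014).
\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{cmz} D. C\'ordoba, L. Mart\'inez-Zoroa, and F. Zheng, \emph{Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$}, Arch. Ration. Mech. Anal.
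\bibitem{ep} T. Ellingsen and E. Palm, \emph{Stability of linear flow}, Phys. Fluids 18 (1975).
\bibitem{kms} C. Khor, C. Miao, and X. Su, \emph{Non-uniqueness of Leray--Hopf solutions to the forced fractional Navier--Stokes equations in three dimensions, up to the J. L. Lions exponent}, Bull. Lond. Math. Soc. 55 (2023).
\bibitem{khor-su} C. Khor and X. Su, \emph{Leray--Hopf nonuniqueness for forced 3D Navier--Stokes with logarithmically supercritical diffusion at the Lions exponent}, arXiv preprint (November 2026).
\bibitem{lei-ren} Z. Lei and X. Ren, \emph{A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing}, arXiv:2611.41379.
\bibitem{lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
\bibitem{luo-titi} T. Luo and E. S. Titi, \emph{Non-uniqueness of weak solutions to hyperviscous Navier--Stokes equations: on sharpness of J.-L. Lions exponent}, Calc. Var. Partial Differential Equations 59 (2020).
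\bibitem{mb} A. Majda and A. Bertozzi, \emph{Vorticity and incompressible flow}, Cambridge University Press, 2002.
\bibitem{miller} E. Miller, \emph{Finite-time blowup for the Fourier-restricted Euler and hypodissipative Navier--Stokes model equations}, arXiv preprint (2023).
\bibitem{openai} OpenAI, \emph{Finite time blowup for Navier--Stokes}, manuscript (September 2026).
\bibitem{palasek} S. Palasek, \emph{Finite-time blow-up in an elementary model of the 3D Navier--Stokes equations}, arXiv:2605.13827.
\bibitem{rt} M. Romito and F. Triggiano, \emph{Non-uniqueness of weak solutions for a logarithmically supercritical hyperdissipative Navier--Stokes system}, arXiv preprint (2024).
\bibitem{tao-log} T. Tao, \emph{Global regularity for a logarithmically supercritical hyperdissipative Navier--Stokes equation}, Anal. PDE 2 (2009).
\bibitem{tao-avg} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016).
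\bibitem{waleffe} F. Waleffe, \emph{The nature of triad interactions in homogeneous turbulence}, Phys. Fluids A 4 (1992).
\end{thebibliography}

\end{document}
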